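# Soliton resolution for the fractional Schrödinger equation with a point nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $i\partial_t\psi=(-\Delta)^s\psi\pm|\psi|^{2\sigma}\psi\,\delta$ on $\mathbb R$, for $s>1/2$ and arbitrary data in $H^s$. For every power other than the mass-critical one, each solution either blows up in finite time or splits into at most one standing wave, a free wave, and a remainder tending to zero in $\dot H^s\cap L^\infty$. For $s=1$ this solves, for power nonlinearities, a global attraction problem posed by Komech, Komech and Kopylova. We also prove scattering for all defocusing powers, mass-critical scattering in $L^2$ below the ground state, and blow-up for all negative-energy data at critical and supercritical powers.

## 1. Results

Let $s>1/2$, $\sigma>0$, $H=(-\Delta)^s$ on $\mathbb R$, and $U(t)=e^{-itH}$. Consider
$$i\partial_t\psi=H\psi+N(\psi(t,0))\,\delta,\qquad N(z)=\beta|z|^{2\sigma}z,\qquad \psi(0)=\psi_0. \tag{1}$$
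Multiplying $\psi$ by a constant, we take $\beta=1$ (defocusing) or $\beta=-1$ (focusing). A solution is a continuous $H^s$-valued function satisfying (1) in $H^{-s}$. It *scatters in $X$* if $U(-t)\psi(t)$ converges in $X$ as $t\to\infty$. Negative times are covered by the symmetry $\psi(t)\mapsto\overline{\psi(-t)}$.

Throughout,
$$\gamma=\frac1{2s},\quad \alpha=1-\gamma,\quad c=\frac{\gamma}{\sin\pi\gamma},\quad p=2\sigma+2,\quad \sigma_c=2s-1,\quad M_c=\alpha c^{-1/\alpha},$$
$$M(u)=\|u\|_2^2,\qquad K(u)=\|H^{1/2}u\|_2^2,\qquad E(u)=K(u)+\frac{\beta}{\sigma+1}|u(0)|^p.$$
For $\beta=-1$ there are standing waves $e^{i\omega t}Q_\omega$, $\omega>0$, where
$$G_\omega=(H+\omega)^{-1}\delta,\qquad A_\omega=(\omega^\alpha/c)^{1/(2\sigma)},\qquad Q_\omega=A_\omega^{2\sigma+1}G_\omega .$$
We set $A_0=0$ and $Q_0=0$.

### Previous results

Carlone, Finco and Tentarelli [5] treated $1/2<s\le1$ and data in the nonlinear operator domain. They proved local well-posedness and the conservation laws. They obtained global existence if $\beta>0$, if $\sigma<\sigma_c$, or if $\sigma=\sigma_c$ and the mass is below a Gagliardo–Nirenberg threshold. They proved blow-up for $\beta<0$, $\sigma\ge\sigma_c$ and negative energy, provided the regular part of the datum is a Schwartz function. Ramadan and Stefanov [14] classified the stability of the standing waves.

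More is known for $s=1$, where the $H^1$ theory is due to Adami and Teta [2].

- Holmer and Liu [7] found the sharp thresholds between global existence and blow-up.
- For $\sigma>1$, Adami, Fukuizumi and Holmer [1] proved scattering below the ground state and in the defocusing case. Ardila [3] gave criteria at and above the threshold.
- For $\sigma=1$ and $\beta>0$, Harrop-Griffiths, Killip and Vişan [6] proved scattering for all $L^2$ data. For $\sigma=1$ and $\beta<0$, scattering was known for small data.
- Asymptotic stability near certain standing waves was proved in [4].

Komech and Komech [9] proved that, for the analogous Klein–Gordon equation with polynomial nonlinearity, all finite-energy solutions converge locally to the set of standing waves. Their method needs a bounded spectral gap. The Schrödinger case is stated as an open problem in [10, Open problem (ii)] and [11, §5, Open question II].

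### New results

**Theorem 1.** Let $s>1/2$, $\sigma>0$ and $\psi_0\in H^s$. Equation (1) has a unique maximal solution on an interval $[0,T^*)$. It depends continuously on $\psi_0$ and conserves $M$ and $E$. If $T^*<\infty$, then $|\psi(t,0)|\to\infty$ as $t\to T^*$. Moreover:

**(a) Defocusing case.** If $\beta=1$, then $T^*=\infty$ and $\psi$ scatters in $H^s$.

**(b) Soliton resolution.** Let $\beta=-1$ and $\sigma\ne\sigma_c$. If $\sigma<\sigma_c$, then $T^*=\infty$. Whenever $T^*=\infty$, the solution is bounded in $H^s$, and there are $\omega\ge0$, $\psi_+\in H^s$ and a real function $\theta$ such that
$$\psi(t)=e^{i\theta(t)}Q_\omega+U(t)\psi_++\eta(t),\qquad \|\eta(t)\|_{\dot H^{s'}}+\|\eta(t)\|_\infty\to0\quad(0<s'\le s) \tag{2}$$
as $t\to\infty$, and
$$E(\psi_0)=E(Q_\omega)+K(\psi_+),\qquad M(\psi_0)\ge M(Q_\omega)+M(\psi_+). \tag{3}$$
If $\sigma>\sigma_c$ and $\omega=0$, then $\psi$ scatters in $H^s$.

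**(c) Critical power.** Let $\beta=-1$ and $\sigma=\sigma_c$. If $M=M(\psi_0)<M_c$, then $T^*=\infty$, $\psi$ scatters in $H^s$, and
$$\|\psi(\cdot,0)\|_{L^{4s}(0,\infty)}\le \frac{C_sM^{1/2}}{1-(M/M_c)^{\alpha/2}}. \tag{4}$$
For any mass, a global solution that is bounded in $H^s$ satisfies (2) with a bounded function $\omega(t)\ge0$ in place of $\omega$.

**(d) Blow-up.** If $\beta=-1$, $\sigma\ge\sigma_c$ and $E(\psi_0)<0$, then $T^*<\infty$.

**Corollary 2.** Let $\beta=-1$, $\sigma>\sigma_c$ and $\kappa=\sigma_c(\sigma+1)/(\sigma-\sigma_c)$. Suppose $(EM^\kappa)(\psi_0)<(EM^\kappa)(Q_1)$. If $(KM^\kappa)(\psi_0)<(KM^\kappa)(Q_1)$, the solution is global and scatters in $H^s$. Otherwise it blows up in finite time.

**Corollary 3.** Let $\sigma=\sigma_c$. Equation (1) is globally well-posed and its solutions scatter in $L^2$, for all $\psi_0\in L^2$ if $\beta=1$, and for all $\psi_0\in L^2$ with $M(\psi_0)<M_c$ if $\beta=-1$.

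Solutions with $L^2$ data are defined in §6.4. The threshold $M_c$ is sharp: for $\sigma=\sigma_c$ the standing waves have mass $M_c$, and $(1+\epsilon)Q_1$ has negative energy.

To my knowledge, the following are new for every $s$, **including $s=1$**:

- the resolution (2) for arbitrary data;
- the boundedness of all global supercritical solutions;
- part (a) for $\sigma<\sigma_c$;
- focusing critical scattering up to the mass $M_c$.

Part (d), Corollary 2 and the remaining scattering statements are new for $s\neq1$.

Two things are not claimed. Outside the scattering cases listed above, I do not prove $\|\eta(t)\|_2\to0$; by (2), any mass left in $\eta$ concentrates at frequency zero. I also do not describe unbounded global solutions when $\sigma=\sigma_c$.

The passage to limit trajectories and the final use of Titchmarsh's theorem follow the strategy of [9]. The main new ingredient is Theorem 4, which overcomes the unbounded spectral gap by showing that a non-radiating trace $\psi(t,0)$ is an entire function of $t$.

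## 2. Preliminaries and local theory

Inner products are antilinear in the first entry. The unitary Fourier transforms in space and time are denoted by $\hat u(k)$ and $\tilde g(\xi)$. We write $\operatorname{spec}g=\operatorname{supp}\tilde g$, so that $\operatorname{spec}e^{i\omega t}=\{\omega\}$. We abbreviate $\lambda=|k|^{2s}$, $q(t)=\psi(t,0)$ and $r=N(q)$.

The formula $\langle\delta,\Phi(H)\delta\rangle=\frac\gamma\pi\int_0^\infty\Phi(\lambda)\lambda^{-\alpha}d\lambda$ gives
$$\langle\delta,e^{-zH}\delta\rangle=\frac{c\,z^{-\gamma}}{\Gamma(\alpha)}\quad(\operatorname{Re}z>0),$$
$$G_\omega(0)=c\omega^{-\alpha},\qquad M(G_\omega)=\alpha c\omega^{-\alpha-1},\qquad K(G_\omega)=\gamma c\omega^{-\alpha}.$$
Hence, for $\beta=-1$ and $\omega>0$,
$$Q_\omega(0)=A_\omega,\quad K(Q_\omega)=\gamma A_\omega^p,\quad M(Q_\omega)=\frac{\alpha A_\omega^p}{\omega},\quad E(Q_\omega)=\Big(\gamma-\frac1{\sigma+1}\Big)A_\omega^p. \tag{5}$$
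The last coefficient has the sign of $\sigma-\sigma_c$.

For $a,b\ge0$, elementary calculus gives
$$\inf_{\omega>0}\big[K(G_\omega)^{1/2}a+\omega M(G_\omega)^{1/2}b\big]=(a^2/\gamma)^{\gamma/2}(b^2/M_c)^{\alpha/2}. \tag{6}$$
Since $u(0)=\langle H^{1/2}G_\omega,H^{1/2}u\rangle+\omega\langle G_\omega,u\rangle$, we recover the known sharp inequality
$$\|u\|_\infty^2\le (K(u)/\gamma)^\gamma(M(u)/M_c)^\alpha. \tag{7}$$
Equality is attained by $Q_\omega$ at $x=0$.

For $u\in H^s$ let $f_u(t)=(U(t)u)(0)$. Its spectrum lies in $(-\infty,0]$, and $|f_u|^2$ is bounded by the right side of (7). It tends to zero at infinity by the Riemann–Lebesgue lemma. Cauchy–Schwarz, Plancherel and Sobolev embedding give
$$|f_u(t+h)-f_u(t)|\le CK(u)^{1/2}|h|^{\alpha/2},\qquad \|f_u\|_{L^{4s}}\le C\|f_u\|_{\dot H^{\alpha/2}}\le C\|u\|_2. \tag{8}$$

Whenever $\tilde g$ is a function on $(-\infty,0)$, define $\mathcal Rg$ by $\widehat{\mathcal Rg}(k)=-i\tilde g(-\lambda)$. For integrable $g$ this is $-i\int g(t)U(-t)\delta\,dt$. We have
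$$M(\mathcal Rg)=2\gamma\int_{-\infty}^0|\xi|^{-\alpha}|\tilde g|^2d\xi,\qquad K(\mathcal Rg)=2\gamma\int_{-\infty}^0|\xi|^{\gamma}|\tilde g|^2d\xi. \tag{9}$$
Duhamel's formula reads
$$U(-t)\psi(t)-U(-a)\psi(a)=\mathcal R(1_{[a,t]}r),\qquad t\ge a. \tag{10}$$
Apply $U(t)$, pair with $\delta_\epsilon=e^{-\epsilon H}\delta$, and let $\epsilon\to0$. This gives the *charge equation*
$$q(t)=f_{\psi(a)}(t-a)-c\,\mathcal I(1_{[a,t]}r)(t),\qquad \mathcal Ig(t)=\frac{e^{i\pi\alpha/2}}{\Gamma(\alpha)}\int_{-\infty}^t\frac{g(\tau)\,d\tau}{(t-\tau)^{\gamma}}. \tag{11}$$
The operator $\mathcal I$ has symbol $1/m$, where $m(\xi)=\xi^\alpha$ for $\xi\ge0$ and $m(\xi)=e^{-i\pi\alpha}|\xi|^\alpha$ for $\xi<0$. By (8) and (11),
$$|q(t+h)-q(t)|\le CK(\psi(t))^{1/2}h^{\alpha/2}+Ch^\alpha\sup_{[t,t+h]}|r|. \tag{12}$$

We also use the following standard fact.

**(T)** For $|a|<1/2$, multiplication by $1_{[t,\infty)}$ is bounded on $H^a(\mathbb R)$ and on $\dot H^a(\mathbb R)$, uniformly in $t$. By density of $C_c^\infty$, it tends strongly to zero as $t\to\infty$.

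**Local theory.** The regularized problem
$$i\partial_t\psi^\epsilon=H\psi^\epsilon+N(q^\epsilon)\delta_\epsilon,\qquad q^\epsilon=\langle\delta_\epsilon,\psi^\epsilon\rangle,\qquad\psi^\epsilon(0)=\psi_0,$$
has a smoothing, locally Lipschitz nonlinearity. Its solution is global and conserves $M$ and $K+\frac\beta{\sigma+1}|q^\epsilon|^p$.

The function $q^\epsilon$ solves a Volterra equation with free term $f_{e^{-\epsilon H}\psi_0}$ and kernel $-ic\,\Gamma(\alpha)^{-1}(2\epsilon+it)^{-\gamma}$. The case $\epsilon=0$ is (11). These equations are uniform contractions on a ball of $C[-T,T]$, with $T$ depending only on $\|\psi_0\|_{H^s}$. The free terms converge uniformly and the kernels converge in $L^1_{\rm loc}$. So $q^\epsilon$ converges uniformly to a solution $q$ of the charge equation. It is unique by the singular Gronwall inequality.

Define $\psi$ by (10). Then $\psi^\epsilon(t)\to\psi(t)$ in $H^{-s}$, and weakly in $H^s$ by the conservation laws. Hence $\psi$ is bounded in $H^s$, $\psi(t,0)=q(t)$, and $M$ and $E$ do not exceed their initial values. By uniqueness, we may restart this construction at any time and in either direction. Therefore $M$ and $E$ are constant.

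If $\psi_{0,n}\to\psi_0$ in $H^s$, the charges converge uniformly. For $t_n\to t$ we then have $\psi_n(t_n)\to\psi(t)$ in $H^{-s}$, and $M+K$ converges by conservation. So the convergence holds in $H^s$. This proves continuity in time and continuous dependence.

If $T^*<\infty$, then $\|\psi(t)\|_{H^s}\to\infty$, and hence $|q(t)|\to\infty$. Finally, (7) and conservation show that $\psi$ is global and bounded in $H^s$ if $\beta=1$, if $\sigma<\sigma_c$, or if $\sigma=\sigma_c$ and $M<M_c$.

## 3. A rigidity theorem

The Marchaud derivative
$$\mathcal D\chi(t)=\frac{\alpha e^{-i\pi\alpha/2}}{\Gamma(1-\alpha)}\int_0^\infty\frac{\chi(t)-\chi(t-h)}{h^{1+\alpha}}\,dh$$
is bounded from $W^{1,1}$ to $L^1$ and has symbol $m$. If $\chi\in C_c^\infty$, the support of $\mathcal D\chi$ is bounded below and $\mathcal I\mathcal D\chi=\chi$. For bounded $q$ and $F$, we write $\mathcal Dq=F$ if $(\mathcal D\chi)*q=\chi*F$ for all $\chi\in C_c^\infty$, and hence for all $\chi\in W^{1,1}$.

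We use three classical results.

- A bounded continuous function has spectrum in $[0,\infty)$ if and only if it is the boundary value of a bounded holomorphic function on the upper half-plane $\mathbb C_+$. The extension is its Poisson integral.
- *Krein's theorem* [12, Lecture 16]. An entire function that is a quotient of bounded holomorphic functions in each of $\mathbb C_\pm$ has exponential type. If it is also bounded on $\mathbb R$, its spectrum is compact by the Paley–Wiener–Schwartz theorem.
- *Titchmarsh's theorem* [8, Theorem 4.3.3]. For nonzero compactly supported distributions on $\mathbb R$, $\min\operatorname{supp}(u*v)=\min\operatorname{supp}u+\min\operatorname{supp}v$.

**Theorem 4.** Let $0<\alpha<1$, $\sigma>0$ and $b\in\mathbb R\setminus\{0\}$. Let $q:\mathbb R\to\mathbb C$ be bounded and continuous, and put $F=b|q|^{2\sigma}q$. If $\mathcal Dq=F$ and $\operatorname{spec}F\subset[0,\infty)$, then $q(t)=Ae^{i\omega t}$ for some $A\in\mathbb C$ and $\omega\ge0$.

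**Proof.** Assume $q\not\equiv0$.

*Step 1: a contour formula.* If $\tilde\phi\in C_c^\infty(-\infty,0)$, then $\phi=\mathcal D\chi$ with $\tilde\chi=\tilde\phi/m$, so $\phi*q=\chi*F=0$. Thus $\operatorname{spec}q\subset[0,\infty)$. Both $q$ and $F$ extend to bounded holomorphic functions on $\mathbb C_+$, continuous up to $\mathbb R$, and $|q'(z)|\le C/\operatorname{Im}z$.

Let $P_h$ be the Poisson kernel. The function
$$\Phi=\mathcal DP_h+\frac{i}{\Gamma(1-\alpha)}\int_0^\infty P'_{h+y}\,y^{-\alpha}dy$$
is in $L^1$, and its Fourier transform vanishes on $[0,\infty)$. Hence $\Phi*q=\lim_{\epsilon\downarrow0}(e^{-i\epsilon t}\Phi)*q=0$. Since $(\mathcal DP_h)*q=P_h*F$, we obtain
$$F(z)=C_\alpha\int_z^{z+i\infty}q'(w)(w-z)^{-\alpha}dw,\qquad z\in\mathbb C_+, \tag{13}$$
with $C_\alpha\ne0$ and the principal branch of the power.

Call a polygonal path *ascending* if $\operatorname{Im}w$ strictly increases along it and it ends in a vertical ray. By Cauchy's theorem and the bound on $q'$, any ascending path from $z$ may be used in (13).

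*Step 2: continuation across the real axis.* The set $\Omega=\{t\in\mathbb R:q(t)\ne0\}$ is open. It is dense, because $q$ cannot vanish on an interval. The function $V=F/(bq)$ is meromorphic in $\mathbb C_+$ and equals $|q|^{2\sigma}>0$ on $\Omega$. By Schwarz reflection it extends meromorphically to $X=\mathbb C_+\cup\Omega\cup\mathbb C_-$.

Write $g^*(z)=\overline{g(\bar z)}$. In a small lower half-disc centred at a point of $\Omega$, the function $V^{1/\sigma}/q^*$ is holomorphic and has boundary values $|q|^2/\bar q=q$. So it continues $q$ across $\Omega$. Consequently $\ell=q'/q$ extends to a single-valued meromorphic function on $X$, given in $\mathbb C_-$ by
$$\ell=\frac{V'}{\sigma V}-\ell^*.$$

Let $Z$ be the set of poles of $V$ and $\ell$. It is discrete in $X$, hence countable. As a solution of $q'=\ell q$, the function $q$ continues along every path in $X\setminus Z$. Any two of its branches at a point differ by a constant factor. The corresponding branches of $F=bVq$ differ by the *same* factor.

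*Step 3: $q$ is entire.* Let $\Pi=\{x+iy:|x|+|y|<L\}$. There are arbitrarily large $L$ with $\partial\Pi\subset X\setminus Z$. Indeed, the condition $\pm L\in\Omega$ holds on a dense open set, and $Z$ excludes only countably many $L$. Fix such an $L$.

Let $\Gamma_1$ and $\Gamma_2$ be the ascending paths that run along $\partial\Pi$ from $-iL$ to $iL$, through $L$ and $-L$ respectively, and then follow the ray $i[L,\infty)$. For small $\epsilon>0$ put
$$S_j=\{w+x:\ w\in\Gamma_j\cup i(-L-\epsilon,-L],\ -\epsilon<x<\epsilon\}.$$
This domain is simply connected, and its part with $\operatorname{Im}z\le L$ lies in $X\setminus Z$. So $q$ and $F$ continue from $S_j\cap\mathbb C_+$ to holomorphic functions $q_j$ and $F_j$ on $S_j$. By Step 2, there is a constant $\mu$ such that $q_1=\mu q_2$ and $F_1=\mu F_2$ near $-iL$.

For $z\in S_j$, consider $C_\alpha\int q_j'(w)(w-z)^{-\alpha}dw$ along an ascending path in $S_j$ starting at $z$. By Cauchy's theorem it does not depend on the path. It is holomorphic in $z$, as one sees by parametrizing an initial segment $[z,z_1]$ linearly, with $z_1$ fixed. By (13) it equals $F_j$ in $S_j\cap\mathbb C_+$, and hence in all of $S_j$.

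Take $z$ on the imaginary axis just below $-iL$, and use these formulas in $F_1(z)-\mu F_2(z)=0$. The integrals over $[z,-iL]$ cancel, leaving
$$\int (w-z)^{-\alpha}\,d\nu(w)=0,\qquad d\nu=q_1'\,dw|_{\Gamma_1}-\mu\,q_2'\,dw|_{\Gamma_2}. \tag{14}$$
The density of $\nu$ is $O(1/|w|)$ at infinity. The integral is therefore holomorphic for $\operatorname{Im}z<-L$, and (14) holds in that whole half-plane.

Differentiate (14), replace $z$ by $z-iy$, and integrate against $y^{\alpha-1}dy$, using
$$\int_0^\infty(\zeta+iy)^{-1-\alpha}y^{\alpha-1}dy=\frac{e^{-i\pi\alpha/2}}{\alpha\,\zeta}\qquad(\operatorname{Im}\zeta>0).$$
Fubini's theorem applies because $|\zeta+iy|\ge(|\zeta|+y)/\sqrt2$. We find that the Cauchy transform
$$\mathcal C(z)=\int\frac{d\nu(w)}{w-z}$$
vanishes for $\operatorname{Im}z<-L$. Hence it vanishes on the connected set $\mathbb C\setminus(\overline\Pi\cup i[L,\infty))$.

On the open edge from $L$ to $iL$, the density of $\nu$ is the holomorphic function $q'$. By the jump formula for Cauchy integrals, $\mathcal C=2\pi i\,q'$ on the inner side of this edge, and hence in $\Pi\cap\mathbb C_+$. But $\mathcal C$ is holomorphic in $\Pi$. So $q$ extends holomorphically to $\Pi$. As $L$ is arbitrarily large, $q$ is entire.

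*Step 4: the spectrum is a point.* Near $\Omega$ we have $V=(qq^*)^\sigma$. By unique continuation of harmonic functions, applied to the logarithms of the moduli away from the zeros,
$$|F|=|b|\,|q|\,|qq^*|^\sigma\quad\text{in }\mathbb C_+. \tag{15}$$
Fix an integer $n\ge1+1/\sigma$. By (15), $q^nq^*$ is bounded in $\mathbb C_+$. So $q^*=(q^nq^*)/q^n$ is a quotient of bounded holomorphic functions there. By Krein's theorem, $\operatorname{spec}q$ is compact. Let $[a_1,a_2]\subset[0,\infty)$ be its convex hull.

We have $|q(x+iy)|\le Ce^{-a_1y}$ for $y\ge0$. The same bound holds for $F$. This is trivial if $a_1=0$, and otherwise follows from (13) and Cauchy's estimate. Since $n\sigma\ge1$, (15) gives
$$|q^{n+1}q^*|\le|q|^n\big(1+|qq^*|^{n\sigma}\big)=|q|^n+|F/b|^n\le Ce^{-na_1y}.$$
Thus $\operatorname{spec}(q^{n+1}\bar q)\subset[na_1,\infty)$. By Titchmarsh's theorem, the minimum of this spectrum is $(n+1)a_1-a_2$. Hence $a_2=a_1$. A bounded function with spectrum $\{a_1\}$ is a multiple of $e^{ia_1t}$. ∎

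The theorem is applied through the following lemma.

**Lemma 5.** Let $\psi_n$ solve (1) on $[a_n,b_n]$, where $a_n\to-\infty$ and $b_n\to\infty$ (the case of $[a_n,\infty)$ is allowed). Suppose $K(\psi_n(t))+|q_n(t)|\le C$, and put $r_n=1_{[a_n,b_n]}N(q_n)$. Assume that:

1. the functions $f_n(t)=f_{\psi_n(a_n)}(t-a_n)$ are uniformly bounded and tend to zero pointwise;
2. $\tilde r_n\to0$ as distributions on $(-\infty,0)$.

Then a subsequence of $q_n$ converges locally uniformly to $e^{i\theta}A_\omega e^{i\omega t}$ for some $\theta\in\mathbb R$ and $\omega\ge0$. If $\beta=1$, then $\omega=0$.

**Proof.** By (12) and Arzelà–Ascoli, a subsequence converges locally uniformly to a bounded continuous function $q$. Then $r_n\to N(q)$ in $\mathcal S'$, so $\operatorname{spec}N(q)\subset[0,\infty)$.

The uniformly bounded functions $u_n=1_{[a_n,b_n]}(q_n-f_n)$ equal $-c\mathcal Ir_n$ on $(-\infty,b_n]$. Fix $\chi\in C_c^\infty$ and $t\in\mathbb R$. Since the support of $\mathcal D\chi$ is bounded below, for large $n$ we have
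$$(\mathcal D\chi*u_n)(t)=-c(\chi*r_n)(t).$$
Dominated convergence gives $\mathcal Dq=-cN(q)$. By Theorem 4, $q=Ae^{i\omega t}$. If $A=0$, take $\omega=0$. Otherwise $\omega^\alpha=-c\beta|A|^{2\sigma}$, so $\beta=-1$ and $|A|=A_\omega$. ∎

## 4. Resolution of bounded solutions

**Proposition 6.** Let $\psi$ be global and bounded in $H^s$. Define $\omega(t)\ge0$ and $\theta(t)$ by $q(t)=e^{i\theta(t)}A_{\omega(t)}$. There is $\psi_+\in H^s$ such that
$$\|\psi(t)-U(t)\psi_+-e^{i\theta(t)}Q_{\omega(t)}\|_{\dot H^s}\to0. \tag{16}$$
If $\beta=-1$ and $\sigma\ne\sigma_c$, then $\omega(t)$ has a limit $\omega$, and (3) holds.

**Proof.** *The radiation.* By (9) and (10), the Fourier transforms of $1_{[0,T]}r$ are bounded in
$$\mathcal W=L^2\big((-\infty,0),(|\xi|^{-\alpha}+|\xi|^\gamma)\,d\xi\big).$$
They converge as distributions when $T\to\infty$, and hence weakly in $\mathcal W$. So the transform of $1_{[0,\infty)}r$, restricted to $\xi<0$, lies in $\mathcal W$. Moreover $U(-t)\psi(t)$ has a weak limit $\psi_+$ in $H^s$, and
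$$v(t):=\psi(t)-U(t)\psi_+=-\mathcal R\big(1_{[0,\infty)}\,r(t+\cdot)\big). \tag{17}$$

*Splitting the source.* Extend $r$ to $t<0$ by $r(t)=\max(1+t,0)\,r(0)$. The added piece has Fourier transform $O((1+|\xi|)^{-1})$, so $\tilde r|_{\xi<0}\in\mathcal W$. By (12), $r$ belongs to the space $C^{\alpha/2}(\mathbb R)$ of bounded Hölder functions.

Define $r_-\in H^{\gamma/2}(\mathbb R)$ by $\tilde r_-=\tilde r$ on $\xi<0$ and $\tilde r_-=0$ on $\xi>0$. Let $\zeta$ be smooth, equal to $1$ for $\xi\le-2$ and to $0$ for $\xi\ge-1$. Then $r_-$ is the sum of $\zeta(-i\partial_t)r$ and a band-limited $L^2$ function. Smooth symbols of order zero preserve $C^{\alpha/2}$, so $r_-\in C^{\alpha/2}\cap L^2$. In particular, $r_-$ is bounded and tends to zero at infinity. The function $r_+=r-r_-$ is bounded and continuous with spectrum in $[0,\infty)$, so it extends boundedly and holomorphically to $\mathbb C_+$.

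By (9) and (T), the contribution of $r_-$ to (17) has $\dot H^s$ norm at most
$$C\|1_{[t,\infty)}r_-\|_{H^{\gamma/2}}\to0.$$
Call the contribution of $r_+$ to (17) $w(t)$. In its Fourier integral, insert a factor $e^{-\epsilon h}$, rotate the half-line $h>0$ to the positive imaginary axis, and let $\epsilon\to0$. This gives, for $k\neq0$,
$$\hat w(t,k)=-\frac1{\sqrt{2\pi}}\int_0^\infty e^{-\lambda y}\,r_+(t+iy)\,dy,\qquad\text{so}\qquad |\hat w(t,k)|\le C|k|^{-2s}. \tag{18}$$

*Convergence.* Let $t_n\to\infty$. Lemma 5 applies to $\psi(t_n+\cdot)$ with $a_n=-t_n$, since both of its numbered hypotheses follow from the Riemann–Lebesgue lemma. Along a subsequence, $q(t_n+t)\to Ae^{i\omega t}$ with $A=e^{i\theta}A_\omega$.

Then $r_+(t_n+t)\to N(A)e^{i\omega t}$ boundedly and pointwise. Taking Poisson integrals gives $r_+(t_n+iy)\to N(A)e^{-\omega y}$. By (18),
$$\hat w(t_n,k)\to-\frac{N(A)}{\sqrt{2\pi}\,(\lambda+\omega)}=e^{i\theta}\hat Q_\omega(k).$$
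Since $2s>1$, dominated convergence gives convergence in $L^2(\{|k|>\epsilon\},|k|^{2s}dk)$ for each $\epsilon>0$. The region $|k|\le\epsilon$ contributes at most $C\epsilon^{2s}$ to $K(v(t_n)-e^{i\theta}Q_\omega)$, because $v$ is bounded in $L^2$. Therefore
$$v(t_n)\to e^{i\theta}Q_\omega\ \text{ in }\dot H^s,\qquad q(t_n)\to e^{i\theta}A_\omega.$$
The map $e^{i\theta}A_\omega\mapsto e^{i\theta}Q_\omega$ is continuous from $\mathbb C$ to $\dot H^s$. As the sequence $t_n$ was arbitrary, (16) follows.

*The frequency.* Since $U(-t)v(t)\rightharpoonup0$ in $H^s$,
$$K(\psi(t))=K(\psi_+)+K(v(t))+o(1),\qquad M(\psi(t))=M(\psi_+)+M(v(t))+o(1).$$
Passing to the limit along the subsequences above, with weak lower semicontinuity for the mass, gives (3) for every limit point $\omega$ of $\omega(t)$. If $\beta=-1$ and $\sigma\ne\sigma_c$, then $\omega\mapsto E(Q_\omega)$ is injective on $[0,\infty)$ by (5). So the limit point is unique. ∎

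This proves (2) for bounded solutions, in the forms stated in (b) and (c). Indeed, the remainder tends to zero in $\dot H^s$ and is bounded in $L^2$; in the critical case we use $M(Q_{\omega(t)})\le M_c$. Interpolation and (7) give the other norms.

## 5. Blow-up, and boundedness of global solutions

In this section $\beta=-1$. We use a truncated virial argument as in [13, 7]. A Hankel transform first turns $H$ into a local operator, the radial Laplacian in dimension $d=1/s=2\gamma\in(0,2)$.

**Lemma 7.** For $R>0$ and $0\le t<T^*$,
$$0\le C_{R,\psi_0}(1+t)+\int_0^t(t-\tau)\Big[E-\Big(\gamma-\frac1{\sigma+1}\Big)|q(\tau)|^p+\frac{C_sM}{R^2}\Big]d\tau. \tag{19}$$

**Proof.** Let $\Delta_d=\partial_\rho^2+\frac{d-1}\rho\partial_\rho$ and $j(z)=\Gamma(\gamma)(z/2)^{1-\gamma}J_{\gamma-1}(z)$, where $J_{\gamma-1}$ is the Bessel function. Then $j$ is even and entire, $j(0)=1$, and $\Delta_dj=-j$. For even $\phi$ set
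$$\mathcal T\phi(\rho)=\frac1{\sqrt{2\pi}}\int_{\mathbb R}j(\rho|k|^s)\hat\phi(k)\,dk.$$
In the variable $|k|^s$ this is a multiple of the Hankel transform of order $\gamma-1>-1$. By the Hankel–Plancherel theorem, $\mathcal T$ is an isometry from $L^2_{\rm even}$ to $L^2((0,\infty),c_0\rho^{d-1}d\rho)$ for a suitable $c_0>0$. Integrals in $\rho$ below use this measure.

If $\phi\in e^{-\epsilon H}L^2_{\rm even}$, then $\mathcal T\phi$ is smooth and even, and $\mathcal TH\phi=-\Delta_d\mathcal T\phi$. Integration by parts gives $\int|(\mathcal T\phi)'|^2=K(\phi)$.

The even part $\psi_e$ of $\psi$ solves (1) with the same $q$. So $u=\mathcal Te^{-\epsilon H}\psi_e$ satisfies
$$i\partial_tu=-\Delta_du+r\,h_\epsilon,\qquad h_\epsilon=\mathcal T\delta_\epsilon=C\epsilon^{-d/2}e^{-\rho^2/(4\epsilon)}.$$
As $\epsilon\to0$, locally uniformly in $t$,
$$\int\rho^2h_\epsilon^2=C\epsilon^{\alpha}\to0,\qquad \int h_\epsilon u=\langle\delta_{2\epsilon},\psi\rangle\to q. \tag{20}$$

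Choose a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\varphi(\rho)=\int_0^\rho2y\chi(y/R)\,dy$. Then $\varphi\ge0$, $\varphi=\rho^2$ near $0$, $\varphi''\le2$ and $|\Delta_d^2\varphi|\le CR^{-2}$.

Let $W=\int\varphi|u|^2$ and $P=2\operatorname{Im}\int\varphi'\bar uu'$. Integration by parts gives
$$\dot W=P+2\operatorname{Im}\Big(r\int\varphi\bar uh_\epsilon\Big),$$
$$\dot P=4\int\varphi''|u'|^2-\int(\Delta_d^2\varphi)|u|^2+2\operatorname{Re}\Big(\bar r\int\big(2\varphi'u'+(\Delta_d\varphi)u\big)h_\epsilon\Big).$$
There are no boundary terms, because $u$ is smooth and even and $\varphi'$ has compact support.

The functions $\varphi$, $\varphi'$ and $\Delta_d\varphi-2d$ are bounded in modulus by $C_R\,\rho$. By (20) and Cauchy–Schwarz,
$$\dot W=P+o(1),\qquad \dot P\le8K(\psi)-8\gamma|q|^p+CMR^{-2}+o(1),$$
locally uniformly in $t$. Also $W\ge0$, and $W(0)$ and $P(0)$ are bounded independently of $\epsilon$. Integrate twice, let $\epsilon\to0$, and substitute $K=E+|q|^p/(\sigma+1)$. ∎

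**Proof of Theorem 1(d).** Choose $R$ with $E+C_sM/R^2<0$. If $T^*=\infty$, the right side of (19) tends to $-\infty$, a contradiction. ∎

**Proposition 8.** If $\sigma>\sigma_c$ and $T^*=\infty$, then $\psi$ is bounded in $H^s$.

**Proof.** By (19), $|q(t)|$ cannot tend to infinity. So there are times $T_n\to\infty$ at which $\psi(T_n)$ is bounded in $H^s$.

Suppose $q$ is unbounded. Let $t_n$ maximize $|q|$ on $[0,T_n]$, and put $B_n=|q(t_n)|$. Then $B_n\to\infty$ and $t_n\to\infty$. With $\Lambda_n=B_n^{2\sigma/\alpha}$, define
$$\psi_n(t,x)=B_n^{-1}\psi\big(t_n+t/\Lambda_n,\ x/\Lambda_n^\gamma\big),\qquad a_n=-\Lambda_nt_n,\qquad b_n=\Lambda_n(T_n-t_n).$$
These functions solve (1), and the rescaling multiplies $K$ and $E$ by $B_n^{-p}$. On $[a_n,b_n]$ we have $|q_n|\le1=|q_n(0)|$. Hence $K(\psi_n(t))$ is uniformly bounded there, and
$$K(\psi_n(0))\to\frac1{\sigma+1},\qquad K(\psi_n(a_n))+K(\psi_n(b_n))\to0. \tag{21}$$
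The free traces $f_{\psi_n(a_n)}$ and $f_{\psi_n(b_n)}$ are uniformly $O(1/B_n)$.

Clearly $a_n\to-\infty$. The charge equation run backwards from $b_n$ gives
$$|q_n(t)|\le CB_n^{-1}+C\int_t^{b_n}(\tau-t)^{-\gamma}|q_n(\tau)|\,d\tau.$$
If $b_n$ had a bounded subsequence, the singular Gronwall inequality would give $q_n(0)\to0$ along it. So $b_n\to\infty$.

By (9), (10) and (21), $\int_{-\infty}^0|\xi|^\gamma|\tilde r_n|^2d\xi\to0$. Thus Lemma 5 applies. Along a subsequence, $q_n\to e^{i\theta}e^{i\omega t}$ with $A_\omega=1$.

Let $\hat\phi\in C_c^\infty(\mathbb R\setminus\{0\})$. By (10),
$$\langle\phi,\psi_n(0)\rangle=\langle\phi,U(-a_n)\psi_n(a_n)\rangle-i\int_0^\infty\langle\phi,U(h)\delta\rangle\,r_n(-h)\,dh.$$
The first term tends to zero by (21). Since $h\mapsto\langle\phi,U(h)\delta\rangle$ is a Schwartz function, the second tends to
$$ie^{i\theta}\int_0^\infty\langle\phi,U(h)\delta\rangle e^{-i\omega h}dh=e^{i\theta}\langle\phi,G_\omega\rangle=\langle\phi,e^{i\theta}Q_\omega\rangle.$$
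Weak lower semicontinuity, (5) and (21) now give $\gamma=K(Q_\omega)\le1/(\sigma+1)$. This contradicts $\sigma>\sigma_c$. So $q$ is bounded, and conservation bounds $\psi$ in $H^s$. ∎

Propositions 6 and 8 prove all of Theorem 1(b) except its last sentence.

## 6. Scattering

### 6.1. A criterion, and the defocusing case

Following the idea of [6], we pair the charge equation with the nonlinearity. For $T<T^*$ put
$$g=g_T=1_{[0,T]}r,\qquad B_\pm=\int_{\pm\xi>0}|\xi|^{-\alpha}|\tilde g|^2d\xi.$$
By (10), $\|\mathcal Rg\|_2\le2M^{1/2}$. Hence $|\langle g,f_{\psi_0}\rangle|=|\langle\mathcal Rg,\psi_0\rangle|\le2M$. Pairing (11) with $g$ gives
$$\beta\int_0^T|q|^p\,dt=\langle g,f_{\psi_0}\rangle-c\big(B_++e^{i\pi\alpha}B_-\big).$$
Together with (9), this yields
$$B_-\le CM,\qquad \Big|\beta\int_0^T|q|^p\,dt+cB_+\Big|\le CM. \tag{22}$$

**Lemma 9.** If $\psi$ is global and bounded in $H^s$, and $q\in L^p(0,\infty)$, then $\psi$ scatters in $H^s$.

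**Proof.** By (22), $g_T$ is bounded in $\dot H^{-\alpha/2}$. Let $g_\infty$ be a weak limit along a sequence $T_n\to\infty$. Multiplication by $1_{(-\infty,t]}$ is bounded on this space by (T), hence weakly continuous. So $1_{(-\infty,t]}g_\infty=g_t$. By (T) again, $g_t\to g_\infty$ in norm. Then (9) and (10) show that $U(-t)\psi(t)$ converges in $L^2$.

Also $q(t)\to0$, since $q$ is uniformly continuous and in $L^p$. So (16) gives convergence in $\dot H^s$. ∎

If $\beta=1$, then (22) gives $\int_0^\infty|q|^p\,dt\le CM$. This proves Theorem 1(a).

### 6.2. The case $\sigma>\sigma_c$, $\omega=0$

Let $p_0=4s$ and $p_1=2\sigma/\alpha$, so that $p_1>p_0$. By (2), (7) and (8), the functions
$$f_{\psi(T)}=f_{\psi_+}(T+\cdot)+f_{\eta(T)}$$
are bounded in $L^{p_0}$ and tend to zero in $L^\infty(0,\infty)$ as $T\to\infty$. So they tend to zero in $L^{p_1}(0,\infty)$.

For $l\in\{p_0,p_1\}$ we have $\alpha+1/l<1$. The Hardy–Littlewood–Sobolev inequality applied to (11) gives
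$$\|q\|_{L^l(T,T')}\le\|f_{\psi(T)}\|_{L^l(0,\infty)}+C\|q\|_{L^{p_1}(T,T')}^{2\sigma}\|q\|_{L^l(T,T')}.$$
With $l=p_1$, a continuity argument in $T'$ shows that $\|q\|_{L^{p_1}(T,\infty)}\to0$. With $l=p_0$ and $T$ large, we then obtain $q\in L^{p_0}$. As $q$ is bounded and $p>p_0$, Lemma 9 applies. This completes Theorem 1(b).

### 6.3. The focusing critical case

Let $\beta=-1$, $p=4s=2/\gamma$ and $M<M_c$. By Lemma 9 it suffices to prove (4). The idea is to apply the sharp bound (6) with only the positive time frequencies in the kinetic term.

Fix $T$, and extend $\psi|_{[0,T]}$ by the free flow to a function $\Psi$ defined for all times. Then $i\partial_t\Psi=H\Psi+g\delta$, and
$$z(t):=\Psi(t,0)=f_{\psi_0}(t)-c\,\mathcal Ig(t).$$
For $\omega>0$ let $h_\omega(t)=\langle H^{1/2}G_\omega,H^{1/2}\Psi(t)\rangle$, so that
$$z=h_\omega+\omega\langle G_\omega,\Psi\rangle. \tag{23}$$
The equation for $\Psi$ gives $i\partial_t(z-h_\omega)=\omega h_\omega+c\omega^\gamma g$. Equivalently, $(\xi-\omega)\tilde h_\omega=\xi\tilde z+c\omega^\gamma\tilde g$. Since $\tilde z=-c\xi^{-\alpha}\tilde g$ for $\xi>0$, we obtain
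$$\tilde h_\omega=-c\,\frac{\xi^\gamma-\omega^\gamma}{\xi-\omega}\,\tilde g\quad(\xi>0),\qquad \tilde h_\omega=\frac{|\xi|\tilde z-c\omega^\gamma\tilde g}{|\xi|+\omega}\quad(\xi<0). \tag{24}$$
To justify the division, note that the right sides of (24) define a function in $\dot H^{\alpha/2}\subset L^p$. It differs from $h_\omega$ by a multiple of $e^{i\omega t}$. That multiple is zero because $h_\omega(t)\to0$ as $t\to-\infty$.

Define $Y\in L^2(\mathbb R;L^2_x)$ by $\tilde Y(\xi)=-1_{\xi>0}\,\tilde g(\xi)H^{1/2}G_\xi$. By Plancherel and partial fractions,
$$\int\|Y(t)\|_2^2\,dt=\gamma cB_+,\qquad \langle H^{1/2}G_\omega,H^{1/2}G_\xi\rangle=c\,\frac{\xi^\gamma-\omega^\gamma}{\xi-\omega}.$$
Therefore $h_\omega=\langle H^{1/2}G_\omega,Y\rangle+e_\omega$, where
$$\tilde e_\omega=\big(1-m_0(\xi/\omega)\big)\tilde u_1-c\,m_\alpha(\xi/\omega)\,\tilde u_2,$$
$$m_a(\xi)=\frac{|\xi|^a}{1+|\xi|},\qquad \tilde u_1=1_{\xi<0}\tilde z,\qquad \tilde u_2=1_{\xi<0}|\xi|^{-\alpha}\tilde g.$$
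Here $u_1=f_{\psi_0}-ce^{i\pi\alpha}u_2$. By (8), (22) and Sobolev embedding, $\|u_1\|_p+\|u_2\|_p\le CM^{1/2}$.

The symbol $m_\alpha$, and the symbol $m_0$ minus a smooth bump equal to $1$ near zero, have $j$-th derivatives bounded by $C_j|\xi|^{-j}\min(|\xi|^\alpha,|\xi|^{\alpha-1})$. A dyadic decomposition therefore bounds the kernels of $m_0$ and $m_\alpha$ by $C\min(|t|^{-\alpha},|t|^{-1-\alpha})$. This majorant is even, decreasing in $|t|$ and integrable. So, with $\mathcal M$ the Hardy–Littlewood maximal operator,
$$e^*:=\sup_{\omega\in\mathbb Q_{>0}}|e_\omega|\le C(\mathcal Mu_1+\mathcal Mu_2)\ \text{ a.e.},\qquad \|e^*\|_p\le CM^{1/2}.$$

Apply Cauchy–Schwarz in (23) and minimize over rational $\omega$ using (6). For almost every $t\in[0,T]$,
$$|q(t)|\le(M/M_c)^{\alpha/2}\big(\|Y(t)\|_2^2/\gamma\big)^{1/p}+e^*(t).$$
Taking $L^p$ norms and using (22),
$$\|q\|_{L^p(0,T)}\le(M/M_c)^{\alpha/2}(cB_+)^{1/p}+CM^{1/2}\le(M/M_c)^{\alpha/2}\|q\|_{L^p(0,T)}+C'M^{1/2}.$$
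The constants do not depend on $T$. This proves (4) and completes the proof of Theorem 1. ∎

### 6.4. The corollaries

**Proof of Corollary 2.** By (5), $(EM^\kappa)(Q_\omega)$ is positive and independent of $\omega>0$. By (3) and the hypothesis, a global solution must have $\omega=0$, and therefore scatters in $H^s$.

Put $y(t)=(KM^\kappa)(\psi(t))$ and $y_Q=(KM^\kappa)(Q_1)$. Inequality (7) gives
$$EM^\kappa\ge y-C_0y^{\gamma(\sigma+1)}$$
with a constant $C_0$ for which $Q_1$ gives equality. So $y(t)\ne y_Q$ for all $t$.

If $y(0)<y_Q$, then $K$ stays bounded, so the solution is global and scatters. If $y(0)>y_Q$ and the solution were global, scattering would give $y(t)\to EM^\kappa<(EM^\kappa)(Q_1)<y_Q$. This contradicts $y(t)>y_Q$. ∎

**Proof of Corollary 3.** Here $p=4s$. For $\psi_0\in L^2$, the trace $f_{\psi_0}\in L^p$ is defined by (8). A solution means a function $q\in L^p_{\rm loc}[0,\infty)$ satisfying (11) with $a=0$, together with the $\psi$ given by (10). The operators $\mathcal I:L^{p'}\to L^p$ and $\mathcal R:L^{p'}\to L^2$ are bounded, and
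$$\|N(q_1)-N(q_2)\|_{p'}\le C\big(\|q_1\|_p^{2\sigma}+\|q_2\|_p^{2\sigma}\big)\|q_1-q_2\|_p.$$

Suppose two solutions satisfy $\|q_j\|_{L^p(0,T)}\le B$, where $T\le\infty$. Split $[0,T)$ into at most $C(B)$ intervals on which both norms are small. On each interval, absorb the local part of the integral in (11), and bound the contribution of the earlier intervals inductively. This gives
$$\|q_1-q_2\|_{L^p(0,T)}+\sup_{t<T}\|\psi_1(t)-\psi_2(t)\|_2\le C(B)\|\psi_1(0)-\psi_2(0)\|_2.$$
This proves uniqueness and Lipschitz dependence.

Now approximate $\psi_0$ in $L^2$ by $H^s$ data. Their charges are uniformly bounded in $L^p(0,\infty)$, by (22) if $\beta=1$ and by (4) if $\beta=-1$. By the last estimate they converge to a global solution with $q\in L^p(0,\infty)$. Then $r\in L^{p'}(0,\infty)$, and (10) shows that $\psi$ is continuous in $L^2$ and scatters in $L^2$. ∎
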